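\documentclass[10pt]{article}
\usepackage{amsmath,amssymb,amsthm,enumerate}

\swapnumbers
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newcommand\bh[2]{#1^{\{#2\}}}
\newcommand\F{\mathbb{F}}
\newcommand\cB{\mathcal{B}}
\newcommand\cD{\mathcal{D}}
\newcommand\cL{\mathcal{L}}
\newcommand\cO{\mathcal{O}}
\newcommand\cT{\mathcal{T}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Tr}{Tr}

\begin{document}

\begin{center}
{\Large Cospectral Symmetric Powers of Strongly Regular Graphs}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{abstract}
We show that for every $k$ there are non-isomorphic strongly regular graphs
with cospectral symmetric $k$-th powers. For each $m\ge3$ this happens, for all
$k\le c\log v$ at once, in all but finitely many parameter sets of primitive
strongly regular graphs with least eigenvalue $-m$; here $v$ is the number of
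vertices and $c>0$ depends on $m$. Our graphs have Weisfeiler--Leman dimension
of order $\log v$, which is the largest possible in this class, and the
construction also gives finite groups of logarithmic dimension. We also prove
that, for $k\ge2$, the dimension needed to determine the spectrum of the
symmetric $k$-th power is exactly $2k-2$.
\end{abstract}

\section{Introduction}

Place $k$ indistinguishable tokens on distinct vertices of a graph $X$. The
possible placements are the vertices of the \textsl{symmetric $k$-th power}
$\bh Xk$, and two placements are adjacent if one is reached from the other by
sliding a token along an edge. Audenaert, Godsil, Royle and Rudolph \cite{AGRR}
studied the spectrum of $\bh Xk$ as a test for isomorphism. Their main theorem
says that strongly regular graphs with equal parameters have cospectral
symmetric squares. Their computations pointed the other way for cubes, which
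separated all the strongly regular graphs they tried, on up to 36 vertices.

For arbitrary graphs the test is known to fail for every $k$. Call two graphs
\textsl{$r$-equivalent} if the $r$-dimensional Weisfeiler--Leman algorithm does
not distinguish them. Alzaga, Iglesias and Pignol \cite{AIP} proved that
$2k$-equivalent graphs have cospectral symmetric $k$-th powers, so that the
graphs of Cai, F\"urer and Immerman \cite{CFI} are counterexamples. Barghi and
Ponomarenko \cite{BP} obtained counterexamples independently, and Gai et al.\
\cite{Gai} showed that a local version of the $2k$-dimensional algorithm is
enough.

These counterexamples are not strongly regular, and Smith \cite{Smith}, who
extended them to walks of interacting bosons, left the strongly regular case
open. As far as we know, it has not been decided whether one fixed dimension of
the algorithm identifies all strongly regular graphs. Cai, Guo, Gavrilyuk and
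Ponomarenko \cite{CGGP} found a prolific family for which dimension four
suffices. The corresponding question for finite groups goes back to Brachter
and Schweitzer \cite{BS}.

Our main result, Theorem~\ref{thm:main}, answers these questions about powers
and dimension. Fix $m\ge3$, and take the parameters of any primitive strongly
regular graph with least eigenvalue $-m$ on sufficiently many vertices, say
$v$. We construct $v^{c\log v}$ non-isomorphic graphs with these parameters
whose symmetric $k$-th powers are cospectral for every $k\le c\log v$. They are
$r$-equivalent with $r$ of order $\log v$, and this order cannot be increased
(Theorem~\ref{thm:upper}). For $m=3$ there are vertex-transitive examples,
coming from groups that are themselves indistinguishable in logarithmic
dimension (Theorem~\ref{thm:groups}).

We begin by sharpening the link between spectra and equivalence. For $k\ge2$,
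we show that $r$-equivalence forces the symmetric $k$-th powers to be
cospectral if and only if $r\ge2k-2$ (Theorems~\ref{thm:suff}
and~\ref{thm:nec}). Strongly regular graphs with equal parameters are
$2$-equivalent, so the case $k=2$ contains the theorem of \cite{AGRR}. The
proof counts homomorphisms, using \cite{Dvorak,Neuen,Seppelt}; for related work
on how equivalence passes through graph operations, see Kunisky and Sawczuk
\cite{KS}.

The construction rests, like that of \cite{CFI}, on a linear system that can be
solved locally but not globally. Our local pieces are subspaces, and we control
them by a closure operation modelled on Hrushovski's predimension \cite{Hr}.
Translating fibres by local solutions is a familiar strategy in pebble games;
Pikhurko and Verbitsky \cite{PV} recently used it on dense graphs in
logarithmic dimension.

\section{Preliminaries}

We use two descriptions of $r$-equivalence \cite{CFI,Hella}. First, $X$ and $Y$
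are $r$-equivalent if and only if they satisfy the same sentences of
first-order logic with counting quantifiers and $r+1$ variables. Second, they
are $r$-equivalent if and only if Duplicator can play the following game for
ever. There are $r+1$ pairs of pebbles, initially off the graphs. In each round
Spoiler picks up a pair, Duplicator chooses a bijection $V(X)\to V(Y)$, and
Spoiler puts the pair on a vertex of $X$ and its image. The pebbles must always
define an isomorphism between the induced subgraphs that they cover.

Let $\hom(F,X)$ be the number of homomorphisms from $F$ to $X$. In the next
result, sufficiency is due to Dvo\v r\'ak \cite{Dvorak}, and necessity combines
the main theorem of Neuen \cite{Neuen} with a lemma of Seppelt \cite{Seppelt}.

\begin{theorem}\label{thm:hom}
Let $F_1,\ldots,F_s$ be pairwise non-isomorphic graphs, let $c_1,\ldots,c_s$ be
non-zero reals and let $r\ge1$. The function $\sum_ic_i\hom(F_i,X)$ takes equal
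values on every two $r$-equivalent graphs if and only if each $F_i$ has
treewidth at most $r$.\qed
\end{theorem}

Fix $m\ge3$. By a \textsl{design} we mean a set of points with a collection of
$m$-subsets, called blocks, such that two points lie in at most one block. It
is a \textsl{Steiner system} of order $n$ if it has $n$ points and every two
lie in a block. It is a \textsl{transversal design} of order $n$ if its points
fall into $m$ classes of size $n$, and two points lie in a block exactly when
their classes differ. For $m=3$ this is a Latin square.

The \textsl{block graph} of a design has the blocks as vertices, adjacent when
they meet. For each of the two types just defined it is strongly regular, with
parameters determined by $m$ and $n$, and for large $n$ its least eigenvalue is
$-m$. A strongly regular graph is \textsl{primitive} if it and its complement
are connected. The following converse is in Neumaier \cite{Neumaier}.

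\begin{theorem}\label{thm:neumaier}
All but finitely many primitive strongly regular graphs with least eigenvalue
$-m$ are block graphs of transversal designs or Steiner systems with blocks of
size $m$.\qed
\end{theorem}

We will also need the standard way of recovering a design from its graph.

\begin{lemma}\label{lem:cliques}
Any set of more than $m^2-m+1$ pairwise intersecting blocks has a common point.
Hence, among designs with more than $m^2-m+1$ blocks on every point, those with
isomorphic block graphs are isomorphic.
\end{lemma}

\begin{proof}
Some point of a given member of the set lies in at least $m+1$ members. A block
missing that point could meet at most $m$ of them. So in the designs described,
the points correspond to the maximal cliques of size greater than $m^2-m+1$.
\end{proof}

\section{Counting Closed Walks}

Let $M_k$ be the adjacency matrix of $\bh Xk$, and let $\ell\ge1$. Label the
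tokens $1,\ldots,k$. A \textsl{schedule} of length $\ell$ consists of a
sequence $i_1,\ldots,i_\ell$ of tokens and a permutation $\sigma$ of the
tokens. A walk follows the schedule if token $i_j$ moves at step $j$ and each
token $i$ finishes where $\sigma(i)$ began. A closed walk in $\bh Xk$, with a
labelling of its initial placement, follows exactly one schedule.

Given a schedule, consider the pairs $(i,j)$, where $i$ is a token and
$0\le j\le\ell$ is a time. Identify $(i,j-1)$ with $(i,j)$ if $i\ne i_j$, and
identify $(i,\ell)$ with $(\sigma(i),0)$. We call the resulting classes
\textsl{stays}. Let $T$ be the multigraph on the stays with an edge from
$(i_j,j-1)$ to $(i_j,j)$ for each $j$. Each cycle of $\sigma$ gives a component
of $T$, which we call a \textsl{track}. A track is an isolated vertex if its
tokens never move. Otherwise it is a cycle, possibly of length one or two.

A \textsl{meeting} consists of a time $j\in\{1,\ldots,\ell\}$ and an unordered
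pair of distinct tokens $i,i'$. If $P$ is a set of meetings, we form $T/P$ by
identifying the stays of $(i,j)$ and $(i',j)$ for each meeting in $P$. The
labelled walks that follow the schedule are the homomorphisms $T\to X$ under
which no meeting takes place. By inclusion and exclusion,
\begin{equation}\label{eq:trace}
k!\,\Tr(M_k^\ell)=\sum_{\text{schedules}}\ \sum_P(-1)^{|P|}\hom(T/P,X).
\end{equation}
Here parallel edges may be merged, and terms with a loop vanish.

\begin{lemma}\label{lem:width}
The treewidth of $T/P$ is at most $\max\{2k-2,2\}$.
\end{lemma}

\begin{proof}
List the meetings of $P$ as $p_1,\ldots,p_N$ in order of time, breaking ties
arbitrarily. Following a track, and passing from token $i$ to $\sigma(i)$ at
time $\ell$, we encounter its meetings in a cyclic order. Let $H$ be the
multigraph on $P$ with an edge from each meeting to the next along each track.
We get $T/P$ from $H$ by contracting the edges along which there is no move,
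subdividing those along which there are several, and adding the tracks that
have no meetings. So it suffices to show that $H$ has treewidth at most $2k-2$
when $N\ge1$.

Starting just after $p_s$, follow each token backwards along its track to the
most recent meeting, if there is one. Let $B_s$ be the set of meetings found.
Two tokens lead back to $p_s$, so $|B_s|\le k-1$. The corresponding set $B_0$
at time $0$ equals $B_N$. Further, $B_s\subseteq B_{s-1}\cup\{p_s\}$, and every
edge of $H$ joins some $p_s$ to a member of $B_{s-1}$. Consider the sets
\[
B_0\cup B_{s-1}\cup\{p_s\},\qquad s=1,\ldots,N.
\]
They cover all edges of $H$. A meeting in $B_0$ lies in all of them. Any other
meeting $p_s$ enters at step $s$ and, once it has left, does not return. Thus
they form a path decomposition with bags of size at most $2k-1$.
\end{proof}

The traces of the powers of $M_k$ determine its spectrum. So \eqref{eq:trace},
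the lemma and Theorem~\ref{thm:hom} give the following.

\begin{theorem}\label{thm:suff}
If $k\ge2$ and the graphs $X$ and $Y$ are $(2k-2)$-equivalent, then $\bh Xk$
and $\bh Yk$ are cospectral.\qed
\end{theorem}

\section{A Walk of Large Treewidth}

We now show that the dimension cannot be lowered.

\begin{theorem}\label{thm:nec}
For each $k\ge2$ there are $(2k-3)$-equivalent graphs whose symmetric $k$-th
powers are not cospectral.
\end{theorem}

\begin{proof}
For $k=2$, take $C_6$ and two disjoint triangles. They are $1$-equivalent, and
only the second has a triangle in its symmetric square.

Suppose $k\ge3$ and put $q=k-1$. Choose a word in the tokens $1,\ldots,q$ in
which every two distinct tokens are consecutive somewhere, and call it a
\textsl{round}. Run through $3q$ rounds. For each letter $i$ read, move all $k$
tokens once and then let token $k$ meet token $i$. With $\sigma$ the identity,
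this defines a schedule, of length $\ell$ say, and a set $P$. The quotient
$F=T/P$ has no loops, and the tracks of $1,\ldots,q$ remain disjoint in it.

Index the rounds modulo $3q$. Let $Q_j$ consist of the stays of the token
congruent to $j$ modulo $q$ that begin in rounds $j,\ldots,j+q-1$. These sets
are disjoint paths, and $Q_j$ is joined to $Q_{j+q}$. If $0<j'-j<q$, then $Q_j$
and $Q_{j'}$ belong to different tokens and both cover round $j'$, so a move of
token $k$ joins them. Hence $F$ has a minor of minimum valency at least $2q$,
and its treewidth is at least $2k-2$.

By Theorem~\ref{thm:hom}, it remains to show that the total coefficient of
$\hom(F,X)$ in \eqref{eq:trace} is not zero. Consider any schedule of length
$\ell$ and any $P$ with $T/P\cong F$. Suppose some track is an isolated vertex.
Discarding its tokens, we see that $F$ with one vertex deleted is a subgraph of
a quotient arising from at most $k-1$ tokens. By Lemma~\ref{lem:width} the
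treewidth of $F$ is then at most $2k-3$, a contradiction. So every track is a
cycle, and there are exactly $\ell$ stays.

Fix such a schedule, and let $O$ be the multigraph on the stays with one edge
for each possible meeting. Group the sets $P$ by the partition of the stays
that they generate. If $O$ has a loop, the sum of $(-1)^{|P|}$ over each group
is zero. Otherwise we use the fact that, in a connected loopless multigraph on
$s$ vertices, the sum of $(-1)^{|P|}$ over the connected spanning edge sets is
non-zero with sign $(-1)^{s-1}$; it is the linear coefficient of the chromatic
polynomial \cite{Rota}. Multiplying over the cells of the partition, we find
that every group with quotient $F$ makes a non-zero contribution of sign
$(-1)^{\ell-|V(F)|}$. So there is no cancellation. For the schedule we
constructed $O$ has no loops, since $\sigma$ is the identity, and therefore at
least one group contributes.
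\end{proof}

\section{Choosing a Sparse Subspace}

We turn to the construction. Let $p$ be an odd prime and $\F$ the field of
order $p$. For a large integer $d$, put
\[
V=\F^d,\qquad Z=\F^{40},\qquad h=\lfloor d/240\rfloor.
\]
We have not tried to optimise these numbers. The space $\Hom(V,Z)$ is dual to
$V^{40}$ under the pairing $\langle w,\rho\rangle=\sum_iw_i(\rho_i)$. Given a
subspace $W$ of $\Hom(V,Z)$, let $R\le V^{40}$ be its annihilator. For
$L\le V$, write $R_L=R\cap L^{40}$.

\begin{lemma}\label{lem:sparse}
There is a subspace $W$ of dimension $3d$ such that
$\dim R_L\le\frac12\dim L$ whenever $\dim L\le6h$.
\end{lemma}

\begin{proof}
Let $W$ be spanned by $3d$ independent uniformly random elements. Suppose
$1\le\ell\le6h$ and put $j=\lfloor\ell/2\rfloor+1$. Since $40\ell\le d$, there
are at most $p^{\ell d+jd}$ ways to choose an $\ell$-dimensional subspace $L$
and $j$ linearly independent vectors in $L^{40}$. These vectors all lie in $R$
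with probability $p^{-3dj}$. As $2j\ge\ell+1$, the condition fails in dimension
$\ell$ with probability at most $p^{-d}$, and $6hp^{-d}<1$. So some choice
works. Enlarging $W$ to dimension $3d$, if necessary, only shrinks $R$.
\end{proof}

Fix such a $W$, and define
\[
\delta(L)=\dim L-\dim R_L.
\]
We say $K\le V$ is \textsl{closed} if $\delta(L)>\delta(K)$ for every subspace
$L$ of dimension at most $6h$ that properly contains $K$.

\begin{lemma}\label{lem:closure}
If $\dim J\le h$, then $J$ lies in a closed subspace of dimension at most
$2\dim J$. In particular, the zero subspace is closed.
\end{lemma}

\begin{proof}
Among the subspaces of dimension at most $6h$ containing $J$, choose $K$ with
$\delta(K)$ least and, subject to this, maximal. Then $K$ is closed, and
$\frac12\dim K\le\delta(K)\le\delta(J)\le\dim J$.
\end{proof}

\section{Extending Local Solutions}

Let $C:V\times V\to Z$ be any alternating bilinear map. We would like a linear
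map $f:V\to W$ such that
\begin{equation}\label{eq:local}
f(x)(y)-f(y)(x)=C(x,y).
\end{equation}
There are $3d^2$ unknowns and $20d(d-1)$ equations, so for most $C$ there is no
solution. We show that nonetheless there are solutions on all small subspaces,
and that they can be chosen so as to extend indefinitely.

A \textsl{splitting} is a bilinear map $\beta:V\times V\to Z$ with
$\beta(x,y)-\beta(y,x)=C(x,y)$; one example is $C/2$. Any bilinear map
$\beta:V\times V\to Z$ gives a linear functional on $V\otimes V^{40}$, which
sends $x\otimes\rho$ to $\langle\beta(x,\cdot),\rho\rangle$. Put
\[
E(K)=K\otimes R+V\otimes R_K,
\]
and call a splitting \textsl{$K$-good} if it vanishes on $E(K)$. In that case
$\beta(x,\cdot)\in W$ for all $x\in K$, and $\beta$ is $L$-good for all
$L\le K$.

\begin{lemma}\label{lem:extend}
Let $K$ be closed with $\dim K\le2h$, and let $K'\ge K$ with
$\dim K'/K\le2h$. For each $K$-good splitting there is a $K'$-good splitting
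that agrees with it on $K\times V$.
\end{lemma}

\begin{proof}
Let $\beta$ be $K$-good. We need a symmetric bilinear map $V\times V\to Z$ that
vanishes on $K\times V$ and agrees with $\beta$ on $E(K')$, for we can then
subtract it from $\beta$. By duality, there is one provided $\beta$ vanishes at
each $\xi\in E(K')$ at which all the symmetric maps vanishing on $K\times V$
are zero. We prove that any such $\xi$ lies in $E(K)$.

Let $\bar V=V/K$, and let $(\xi_1,\ldots,\xi_{40})$ be the image of $\xi$ in
$(\bar V\otimes\bar V)^{40}$. Regard each $\xi_i$ as a bilinear form on
$\bar V^*$. Our assumption gives $\xi_i(\phi,\phi)=0$ for all
$\phi\in\bar V^*$, so $\xi_i$ is alternating. Define
\[
g:\bar V^*\to\bar V^{40},\qquad
g(\phi)=\bigl(\xi_1(\phi,\cdot),\ldots,\xi_{40}(\phi,\cdot)\bigr).
\]
Identify $R/R_K$ with the image of $R$ in $\bar V^{40}$. Because
$\xi\in K'\otimes R+V\otimes R_{K'}$, the image of $g$ lies in $R/R_K$, and
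\[
\operatorname{rank}g\le\dim K'/K+\dim R_{K'}/R_K\le4h.
\]
The last step uses $\delta(K')\ge\delta(K)$.

Let $L/K$ be the annihilator of $\ker g$ in $\bar V$. Then
$\dim L/K=\operatorname{rank}g$, and so $\dim L\le6h$. If $\psi\in\ker g$, then
$\xi_i(\phi,\psi)=-\xi_i(\psi,\phi)=0$ for all $\phi$ and $i$. Hence the image
of $g$ lies in $(L/K)^{40}$, and therefore in $R_L/R_K$. It follows that
\[
\dim R_L/R_K\ge\operatorname{rank}g=\dim L/K,
\]
that is, $\delta(L)\le\delta(K)$. Since $K$ is closed, $L=K$ and $g=0$. Thus
$\xi$ is in the kernel of $V\otimes R\to\bar V\otimes(R/R_K)$, and this kernel
is $E(K)$.
\end{proof}

Suppose $\dim J\le h$. We call a linear map $f:J\to\Hom(V,Z)$
\textsl{admissible} if, for every $L\le V$ with $\dim L\le2h$, there is an
$L$-good splitting $\beta$ with $\beta(x,\cdot)=f(x)$ for all $x\in J$.

\begin{theorem}\label{thm:admissible}
For each alternating map $C$, the following hold.
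\begin{enumerate}[(a)]
\item An admissible map on $J$ takes values in $W$ and satisfies
\eqref{eq:local} for $x,y\in J$.
\item The map on the zero subspace is admissible, as is any restriction of an
admissible map.
\item If $J\le J'$ and $\dim J'\le h$, every admissible map on $J$ extends to
an admissible map on $J'$.
\end{enumerate}
\end{theorem}

\begin{proof}
For (a), take $L=J$ in the definition. The claim about restrictions is
immediate. Now suppose $K$ is closed, $\dim K\le2h$ and $\beta$ is $K$-good.
Lemma~\ref{lem:extend} with $K'=K+L$ shows that $x\mapsto\beta(x,\cdot)$ is
admissible on every subspace of $K$ of dimension at most $h$. Taking $K=0$ and
$\beta=C/2$ completes (b). For (c), use Lemma~\ref{lem:closure} to find a
closed $K\ge J'$ with $\dim K\le2h$. Since the given map is admissible, it
agrees on $J$ with some $K$-good $\beta$, and $x\mapsto\beta(x,\cdot)$ on $J'$
is the required extension.
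\end{proof}

\section{Twisting a Design}

Let $A=V\oplus W\oplus Z$, a space of dimension $4d+40$. For $a=(x,w,z)$ and
$b=(y,w',z')$, define
\[
\omega_C(a,b)=w(y)-w'(x)+C(x,y)\in Z,\qquad a*_Cb=a+b+\omega_C(a,b).
\]
This is Baer's construction \cite{Baer} of a group $G_C$ of exponent $p$ and
class two. A linear map $f:V\to W$ gives a linear automorphism
\[
\theta_f:(x,w,z)\mapsto(x,w+f(x),z)
\]
of $A$. If $f$ is defined only on $J$, then $\theta_f$ is defined on
$A_J=J\oplus W\oplus Z$. When $f$ is admissible, \eqref{eq:local} gives
$\omega_0(\theta_fa,\theta_fb)=\omega_C(a,b)$, and so
\begin{equation}\label{eq:iso}
\theta_f(a*_Cb)=\theta_f(a)*_0\theta_f(b),\qquad a,b\in A_J.
\end{equation}

Assume $p\ge m$. Consider a point set $\Omega=(I\times A)\cup U$, and let
$\theta_f$ act on the second coordinate in $I\times A$ and fix $U$ pointwise.
The \textsl{support} of a block is the span of the $V$-components of its points
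in $I\times A$. We call a design $\cT$ on $\Omega$ a \textsl{frame} if:
\begin{enumerate}[(i)]
\item it is invariant under $\theta_f$ for every linear $f:V\to W$;
\item every block has support of dimension at most two;
\item there are distinct $i_1,\ldots,i_m\in I$ such that $\cT$ contains a
transversal design whose classes are the sets $\{i_\alpha\}\times A$;
\item every point lies in more than $m^2-m+1$ blocks.
\end{enumerate}
Form $\cT_C$ by replacing the transversal design in (iii) with the blocks
\[
B_C(a,b)=\{(i_1,a),\ (i_2,b),\ (i_3,a*_Cb)\}\cup
\{(i_\alpha,a+(\alpha-2)b):4\le\alpha\le m\},
\]
for $a,b\in A$. Points in any two classes determine $a$ and $b$ modulo $Z$,
hence $\omega_C(a,b)$, and hence $a$ and $b$. So these blocks again form a
transversal design, and $\cT_C$ is a design covering the same pairs of points
as $\cT$. Let $X_C$ be its block graph.

\begin{lemma}\label{lem:equiv}
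If $2r+2\le h$, then all the graphs $X_C$ are $r$-equivalent.
\end{lemma}

\begin{proof}
We give a strategy for Duplicator on $X_C$ and $X_0$. Suppose $f$ is admissible
on $J$ and $P\le J$. Then $\theta_f$ maps the blocks of $\cT_C$ with support
$P$ bijectively to those of $\cT_0$ with support $P$. For the new blocks this
holds because \eqref{eq:iso} gives
$\theta_fB_C(a,b)=B_0(\theta_fa,\theta_fb)$. For the others it follows from
(i), after extending $f$ linearly to $V$.

Duplicator keeps an admissible map $f$ on the sum $J$ of the supports of the
pebbled blocks, such that each pebbled block $B$ of $\cT_C$ is paired with
$\theta_fB$. Since $\theta_f$ is injective on points, this pairing preserves
equality and adjacency.

When Spoiler picks up a pair, she restricts $f$ to the new $J$, which has
dimension at most $2r$. For each subspace $P$ of dimension at most two,
Theorem~\ref{thm:admissible} provides an admissible extension $f_P$ of $f$ to
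$J+P$. She maps the blocks with support $P$ by $\theta_{f_P}$, and together
these maps form a bijection $V(X_C)\to V(X_0)$. If Spoiler now chooses a block
with support $P$, she replaces $f$ by $f_P$.
\end{proof}

We show by counting that many of these graphs are non-isomorphic. In the
following, implied constants depend only on $m$ and $p$.

\begin{lemma}\label{lem:count}
If $|\Omega|\le p^{8d+O(1)}$, then the graphs $X_C$ fall into at least
$p^{4d^2-O(d)}$ isomorphism classes.
\end{lemma}

\begin{proof}
There are $p^{20d(d-1)}$ choices for $C$. By (iv) and Lemma~\ref{lem:cliques},
it is enough to show that a fixed design $\mathcal S$ is isomorphic to $\cT_C$
for at most $p^{16d^2+O(d)}$ of them.

Let $e_1,\ldots,e_d$ be a basis of $V$. If $j\ne l$ and $z\in Z$, the blocks
$B_C(e_j,e_l+z)$ and $B_C(e_l,e_j)$ have different $V$-components in every
class but the third. So they meet if and only if $z=-2C(e_j,e_l)$. Each of
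these blocks is determined by its points in the first two classes. Hence, if
$\varphi:\cT_C\to\mathcal S$ is an isomorphism, we can read off $C$ from
$\mathcal S$ and the values of $\varphi$ at the points
\[
(i_1,e_j),\quad(i_2,e_j+z),\qquad1\le j\le d,\ z\in Z.
\]

To count the possibilities for these values, first choose the images of all
points $(i_1,e_j)$, $(i_2,e_j)$ and $(i_1,z)$. This can be done in at most
$|\Omega|^{2d+|Z|}$ ways. The point $(i_3,e_j+z)$ lies on the block through
$(i_1,z)$ and $(i_2,e_j)$, and then $(i_2,e_j+z)$ lies on the block through
$(i_1,0)$ and $(i_3,e_j+z)$. So there are at most $m^2$ further choices for
each pair $(j,z)$. As $|Z|$ is constant, the total is
$|\Omega|^{2d+|Z|}m^{2d|Z|}\le p^{16d^2+O(d)}$.
\end{proof}

\section{Constructing the Graphs}

It remains to find frames that are transversal designs or Steiner systems of
prescribed order. Call $n$ \textsl{feasible} if $m-1$ divides $n-1$ and
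$m(m-1)$ divides $n(n-1)$. This is necessary for a Steiner system of order $n$,
and it depends only on $n$ modulo $m(m-1)$. We quote the following from design
theory.

\begin{theorem}\label{thm:designs}
For each $m\ge3$ there are a constant $\kappa\ge m$ and a prime $p>m$ such that
the following hold whenever $u\ge\kappa$ and $t\ge\kappa u$.
\begin{enumerate}[(a)]
\item There is a transversal design of order $t$, and one of order $t+u$ with a
subdesign of order $u$.
\item If $u$ and $t+u$ are feasible, there is a Steiner system of order $t+u$
with a subsystem of order $u$.
\item There is a family of $m$-subsets of $\F$ in which each non-zero element
occurs exactly once as a difference of two elements of a member.\qed
\end{enumerate}
\end{theorem}

For (a) and (b), take the designs with holes of Dukes and van Bommel \cite{DvB}
and of Dukes, Lamken and Ling \cite{DLL}, and fill the holes using the
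existence theorems of Chowla, Erd\H os and Straus \cite{CES} and Wilson
\cite{W75}. Part (c) holds for all large primes $p\equiv1\pmod{m(m-1)}$ by
\cite{W72}. Fix this $p$. Our frames are versions of the classical singular
direct product.

\begin{lemma}\label{lem:frames}
For every large $n$ there is a frame that is a transversal design of order $n$
and, if $n$ is feasible, one that is a Steiner system of order $n$. In both,
$n=p^{8d+O(1)}$.
\end{lemma}

\begin{proof}
Put $g=m^2(m-1)$ and $s=|A|=p^{4d+40}$, with $d$ as large as possible subject
to $n\ge4\kappa gms^2$. Then $n=p^{8d+O(1)}$. Write $n=n_0+u$, where $gs$
divides $n_0$ and $gs\le u<2gs$. We will take $t=n_0/s$ or $t=n_0/(ms)$, and in
either case $u\ge\kappa$ and $t\ge\kappa u$.

Let $I$ be the disjoint union of sets $I_1,\ldots,I_m$ of size $t$, and let
$\cO$ be a transversal design with these classes, its blocks written as
$m$-tuples. For a set $\cO'$ of $m$-tuples from $I$ and a set $\cD'$ of
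$m$-tuples from $A$, let $\cO'\cdot\cD'$ consist of the sets
\[
\{(j_1,a_1),\ldots,(j_m,a_m)\},\qquad
(j_1,\ldots,j_m)\in\cO',\ (a_1,\ldots,a_m)\in\cD'.
\]
Let $\cL$ be the set of tuples $(a+b,a+2b,\ldots,a+mb)$ with $a,b\in A$, and
let $\cL^*$ consist of those with $b\ne0$. If $\cB$ is a design on a subset of
$I\cup U$, its \textsl{copy at $a$} is obtained by replacing each $j\in I$ with
$(j,a)$. Blocks inside $U$ are shared by all copies and are counted once.

For the transversal design, let $t=n_0/s$, and let $U$ be the disjoint union of
sets $U_1,\ldots,U_m$ of size $u$. Take a transversal design $\cB$ with classes
$I_\alpha\cup U_\alpha$ and a subdesign on $U$. A point of $I_1$ is on $t+u$
blocks of $\cB$, of which at most $(m-1)u$ meet $U$. So some block
$\{i_1,\ldots,i_m\}$ lies in $I$, and by relabelling $\cO$ we may assume it is
also a block of $\cO$. Let $\cT$ consist of $\cO\cdot\cL^*$ and all copies of
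$\cB$. Consider two points from different sets $(I_\alpha\times A)\cup
U_\alpha$. If they are $(j,a)$ and $(j',a')$ with $a\ne a'$, they are covered
once by $\cO\cdot\cL^*$. Otherwise they are covered once by the copies of
$\cB$. Thus $\cT$ is a transversal design of order $ts+u=n$.

For the Steiner system, let $t=n_0/(ms)$ and $|U|=u$. Since $m(m-1)$ divides
$t$, both $u$ and $t+u$ are feasible. Order the coordinates of $A$ with those
of $V$ first, and call a vector \textsl{monic} if its first non-zero coordinate
is $1$. Each $\theta_f$ preserves monic vectors. Order each member of the
family in Theorem~\ref{thm:designs}(c), and let $\cD$ consist of the tuples
\[
(a+\lambda_1b,\ldots,a+\lambda_mb),
\]
where $a\in A$, the vector $b$ is monic and $(\lambda_1,\ldots,\lambda_m)$ is a
member of the family. Any two distinct elements of $A$ occur together in
exactly one of these tuples, and $\cD$ is invariant under each $\theta_f$.

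For each $\gamma$, choose $\cO_\gamma\subseteq I_\gamma^m$ such that any values
in any two positions occur in exactly one tuple; this is a transversal design
of order $t$ with its classes identified. Choose also Steiner systems
$\cB_\gamma$ on $I_\gamma\cup U$, all with the same subsystem on $U$. Let $\cT$
consist of $\cO\cdot\cL$, the sets $\cO_\gamma\cdot\cD$, and all copies of the
systems $\cB_\gamma$. Points $(j,a)$ and $(j',a')$ are covered once by
$\cO\cdot\cL$ if $j$ and $j'$ are in different classes, and once by
$\cO_\gamma\cdot\cD$ if $j,j'\in I_\gamma$ and $a\ne a'$. All remaining pairs
are covered once by the copies. Thus $\cT$ is a Steiner system of order
$mts+u=n$. Here we let $(i_1,\ldots,i_m)$ be any block of $\cO$.

In both cases each family of blocks used is invariant under the maps
$\theta_f$, and the second coordinates in any block lie in the span of two
vectors. This gives (i) and (ii). The blocks
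$\{(i_1,\ldots,i_m)\}\cdot\cL$ belong to $\cT$, which gives (iii), and (iv)
holds because $n$ is large.
\end{proof}

\begin{theorem}\label{thm:main}
For each $m\ge3$ there are constants $c>0$ and $v_0$ with the following
property. Let $X$ be a primitive strongly regular graph with least eigenvalue
$-m$ on $v\ge v_0$ vertices. Then there are at least $v^{c\log v}$ pairwise
non-isomorphic strongly regular graphs with the parameters of $X$, any two of
which are $\lceil2c\log v\rceil$-equivalent and have cospectral symmetric
$k$-th powers for all $k\le c\log v$.
\end{theorem}

\begin{proof}
By Theorem~\ref{thm:neumaier}, $X$ is the block graph of a transversal design
or Steiner system of large order $n$. Lemma~\ref{lem:frames} gives a frame
$\cT$ of the same type and order, with $|\Omega|\le mn=p^{8d+O(1)}$. Each
$\cT_C$ also has this type and order, so $X_C$ has the parameters of $X$. Both
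$d$ and $h$ are of order $\log v$. Lemmas~\ref{lem:equiv} and~\ref{lem:count}
now give the equivalence and the number of graphs, and Theorem~\ref{thm:suff}
gives the cospectrality.
\end{proof}

In particular, the theorem applies to the parameters $(n^2,3n-3;n,6)$ of Latin
square graphs for every large $n$, and to those of Steiner triple systems of
every large order $n\equiv1,3\pmod6$.

\section{Variations}

The simplest frame needs no design theory, and its twists are multiplication
tables of groups. In the pebble game on two groups \cite{BS}, pebbles are
placed on group elements, and Duplicator must ensure that they define an
isomorphism between the subgroups that they generate.

\begin{theorem}\label{thm:groups}
Let $p$ be an odd prime. For large $d$ there are at least $p^{4d^2-O(d)}$
pairwise non-isomorphic groups of order $p^{4d+40}$, exponent $p$ and class
two, on any two of which Duplicator wins with $h=\lfloor d/240\rfloor$ pairs of
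pebbles. Their Latin square graphs are vertex-transitive and pairwise
non-isomorphic, and have cospectral symmetric $k$-th powers for all $k\le h/4$.
\end{theorem}

\begin{proof}
Take $m=3$, $I=\{1,2,3\}$ and $U=\emptyset$, and let $\cT$ have the blocks
$\{(1,a),(2,b),(3,a+b)\}$. This is a frame, and $\cT_C$ is the multiplication
table of $G_C$. Multiplying $a$ on the left and $b$ on the right by elements of
$G_C$ shows that $X_C$ is vertex-transitive. The remaining claims about the
graphs follow from Lemmas~\ref{lem:equiv} and~\ref{lem:count} and
Theorem~\ref{thm:suff}. Non-isomorphic graphs come from non-isomorphic groups.

On $G_C$ and $G_0$, Duplicator plays as in Lemma~\ref{lem:equiv}, taking the
support of $(x,w,z)$ to be the span of $x$. By \eqref{eq:iso}, the map
$\theta_f$ is an isomorphism between subgroups that contain all the pebbled
elements. Composing two such strategies handles any pair $G_C$, $G_{C'}$.
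\end{proof}

A group of order $N$ has at most $\log_2N$ generators, and pebbling them wins
the game against any non-isomorphic group with a bounded number of further
pebbles. So the largest Weisfeiler--Leman dimension of a group of order at most
$N$ is $\Theta(\log N)$.

\section{Limits of Equivalence}

The order of the dimension in Theorem~\ref{thm:main} is best possible. This
follows from known isomorphism tests, as we now explain.

\begin{theorem}\label{thm:upper}
For each $m\ge3$ there is a constant $c'$ such that a primitive strongly
regular graph on $v$ vertices with least eigenvalue $-m$ is isomorphic to every
graph that is $\lceil c'\log v\rceil$-equivalent to it.
\end{theorem}

\begin{proof}
Finitely many graphs can be absorbed into $c'$, so we may assume that our graph
$X$ is the block graph of a transversal design or Steiner system of large order
$n$. Given some points and blocks as parameters, say that an element of the
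design is \textsl{named} if it is the only one satisfying some counting formula
with a bounded number of further variables. We claim that $O(\log n)$
parameters name everything.

For Steiner systems, Babai and Wilmes \cite{BW} and Chen, Sun and Teng
\cite{CST} proved that, after $O(\log n)$ suitable elements are individualised,
colour refinement of the incidence structure separates all elements. Colour
classes are definable with two further variables, and the claim follows. For
transversal designs we use Miller's argument \cite{Miller}. Begin with the
points of one block, which make the classes definable. If a block contains two
named points, then it and all its points are named. So the named points form a
subdesign. A new parameter outside this subdesign at least doubles its order,
and $\log_2n$ steps suffice.

In $X$, a point of the design is represented by a pair of adjacent vertices. By
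Lemma~\ref{lem:cliques}, three distinct blocks are concurrent exactly when they
lie in a clique of size $m^2-m+2$. So the naming formulas translate into
formulas about $X$ with $O(\log n)$ variables. A sentence with $O(\log n)$
variables can then assert that, for some parameters, these formulas pick out
each vertex exactly once, with the adjacencies of $X$. Any graph satisfying
this sentence is isomorphic to $X$.
\end{proof}

Thus, for fixed $m\ge3$, the largest Weisfeiler--Leman dimension of a primitive
strongly regular graph with least eigenvalue $-m$ and at most $v$ vertices is
$\Theta(\log v)$.

Two questions remain. We have not proved that dimension $O(\log v)$ suffices
when the least eigenvalue is unrestricted. Also, Theorem~\ref{thm:upper} limits
equivalence and not cospectrality. We do not know whether non-isomorphic
strongly regular graphs can have cospectral symmetric $k$-th powers for $k$
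much larger than $\log v$, or even for all $k$ at once.

\end{document}
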